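# The exact minimax risk of high-dimensional regression and discriminant analysis with unknown covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the smallest achievable prediction risk in Gaussian linear regression and in Gaussian discriminant analysis, with any fixed number of classes, when $p/n$ is of order one and both signal and covariance are unknown. For every well-conditioned instance we give a closed formula for the asymptotic minimax risk over its rotations. This is also the least risk of any rotation-equivariant learner at that instance, so the bound covers kernel machines and gradient-trained fully connected networks. One tuning-free, polynomial-time spectral method attains the bound at all instances simultaneously. The main step is to show that the component of the signal orthogonal to the sample Krylov space is invisible to every procedure.

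## 1. Introduction

Lolas [1], extending Dobriban and Wager [2], computed the limiting risk of eigenvalue-shrinkage rules in regression and linear discriminant analysis (LDA) with an isotropic random signal. He asked which shrinkage is best for classification and reduced this to a numerical optimization. Behind that question is a larger one: *how well can any method predict when the covariance must be learned from $n\asymp p$ samples, and does shrinkage reach that limit?*

The best previous results are of two kinds.

**Optimality within the class of spectral rules.**

- Serdobolskii [3] optimized over generalized ridge discriminant rules.
- In regression, ridge is the best filter for an isotropic signal [1], and more generally when the signal and population spectral measures are proportional [4].
- Lecoiu et al. [5] found the best regression filter for spiked covariances.
- Lu, Goodhill and Hu [6] attain the risk of the best analytic regression filter adaptively, under general covariance. They note that this filter has a known closed form only in the isotropic and spiked cases.
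- Robinson and Latimer [7] found the best shrinker for Hotelling's test.

**Optimality among all procedures.** Sharp results are known in settings where the covariance need not be learned. Ridge regression is Bayes under an isotropic Gaussian prior, and it is asymptotically minimax over spheres for identity covariance [8]. The Bayes error of Gaussian mixtures is known for identity covariance [9, 10]. For unknown anisotropic covariance, the classification bounds of [11] hold up to constants in the exponent.

**What is new.** We prove a sharp lower bound over *all* procedures, for an arbitrary spectrum and an arbitrary alignment of signal and covariance, and we match it adaptively. To my knowledge no such bound was known. We also obtain closed forms for the optimal risk and the optimal filters, including the LDA shrinker sought in [1]. The matching algorithm is the easy part: it uses the Krylov space of partial least squares, as [6] does.

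## 2. Results

### 2.1 Model and benchmark

Fix $k\ge1$, $C>1$, and a law $\mu$ on $\mathbb R^k$ with $\mathbb E\,yy^\top=I_k$. The pairs $(x_i,y_i)$, $0\le i\le n$, are independent, with
$$y_i\sim\mu,\qquad x_i\mid y_i\sim N(My_i,\Sigma)\ \text{ in }\mathbb R^p. \tag{1}$$
The parameter is $\theta=(M,\Sigma)$, and we write $\Omega=\Sigma^{-1}$. We assume
$$C^{-1}\le p/n\le C,\qquad \|M\|\le C,\qquad C^{-1}I\preceq\Sigma\preceq CI. \tag{2}$$

A *learner* $\mathcal A$ is any measurable, possibly randomized, rule that predicts $y_0$ from $x_0$ and the other $n$ pairs. Its expected loss is $R_n(\mathcal A,\theta)$. We treat two tasks.

- **(C) Classification.** The law $\mu$ has finite support and the loss is 0–1. Taking $y=\pm1$ gives the model of [1, 2]. Taking $y=e_a/\sqrt{\pi_a}$ with probability $\pi_a$ gives $k$ classes with arbitrary proportions and bounded means.
- **(R) Regression.** Here $k=1$, $\mu=N(0,1)$, and the loss is quadratic. This is Gaussian-design linear regression, parametrized by the law of $x$ given $y$.

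For $g\in O(p)$ let $g\theta=(gM,g\Sigma g^\top)$. Our benchmark is
$$R_n^*(\theta)=\inf_{\mathcal A}\ \sup_{g\in O(p)}R_n(\mathcal A,g\theta).$$
The learner in this infimum may know everything about $\theta$ except its orientation.

Call a learner *equivariant* if the law of its prediction is unchanged when $x_0,\dots,x_n$ are all multiplied by the same orthogonal matrix. Equivariant learners have constant risk on each orbit, and applying a Haar-random rotation to the data makes any learner equivariant. Hence
$$R_n^*(\theta)=\inf_{\mathcal A\text{ equivariant}}R_n(\mathcal A,\theta)=\inf_{\mathcal A}\int_{O(p)} R_n(\mathcal A,g\theta)\,dg. \tag{3}$$
Equivariant learners include all spectral rules, $\ell_2$-penalized logistic regression, support vector machines with radial or inner-product kernels, and fully connected networks trained by gradient descent from i.i.d. Gaussian weights [12, 13].

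### 2.2 The formula

Let $\gamma>0$ and let $H$ be a probability measure on $[C^{-1},C]$. Put
$$\Lambda(\zeta)=\zeta+\gamma\int\frac{\sigma\zeta}{\zeta-\sigma}\,dH(\sigma).$$
We use the following standard facts; see [14], and [15] applied to the measure $\gamma\sigma^2dH$.

- For $z\in\mathbb C^+$, the equation $\Lambda(\zeta)=z$ has a unique root $\zeta(z)\in\mathbb C^+$. This root is analytic in $z$ and extends to a continuous injective map on $\mathbb C^+\cup\mathbb R$.
- For real $\lambda$, the equation $\Lambda(\zeta)=\lambda$ has a root in $\mathbb C^+$ exactly when $\operatorname{Im}\zeta(\lambda)>0$, and that root is $\zeta(\lambda)$. These $\lambda$ form a bounded open set $B\subset(0,\infty)$, the *bulk*.
- $1/\zeta(z)$ is the Cauchy transform $\int(z-\lambda)^{-1}d\underline F(\lambda)$ of the companion Marchenko–Pastur law $\underline F$. This law consists of an atom $(1-\gamma)_+$ at $0$ and the density $\operatorname{Im}\zeta/(\pi|\zeta|^2)$ on $B$. In the notation of [1], $\zeta=-1/\underline m$.

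Let $G$ be a measure on $[C^{-1},C]$ with values in the positive semidefinite $k\times k$ matrices. For $\lambda\in B$ put
$$A_j(\lambda)=\int\frac{\sigma^j\,dG(\sigma)}{|\zeta(\lambda)-\sigma|^2},$$
and define
$$\Theta(\gamma,H,G)=\int\frac{dG(\sigma)}{\sigma}-\frac1\pi\int_B\Big[A_{-1}-A_0(I+A_1)^{-1}A_0\Big]\operatorname{Im}\zeta(\lambda)\,d\lambda. \tag{4}$$

For an instance $\theta$, let $H_n$ be the empirical spectral distribution of $\Sigma$, let $G_n(\cdot)=M^\top1_{(\cdot)}(\Sigma)M$, and set $\Theta_n(\theta)=\Theta(p/n,H_n,G_n)$. The first term of (4) is then the Mahalanobis matrix $M^\top\Omega M$. The second is the cost of not knowing $\theta$.

Finally, let $\mathcal R(\Theta)$ be the Bayes risk for predicting $y\sim\mu$ from $\Theta^{1/2}y+N(0,I_k)$. It is continuous and nonincreasing in the semidefinite order. For equiprobable $y=\pm1$ it equals $\Phi(-\sqrt\Theta)$. For task (R) it equals $1/(1+\Theta)$.

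### 2.3 Main theorem

Let $X$ ($p\times n$) and $Y$ ($n\times k$) hold the training data. Put
$$V=XY(Y^\top Y)^{-1},\qquad S=\tfrac1n(X-VY^\top)(X-VY^\top)^\top, \tag{5}$$
using pseudoinverses when needed. The *Krylov learner* $\mathcal A_{\rm K}$ is defined as follows.

1. Set aside $n_0=\lfloor n^{2/3}\rfloor$ examples, and compute $V$ and $S$ from the others.
2. Let $K$ be a basis matrix for the span of the columns of $V,SV,\dots,S^{d-1}V$, where $d=\lfloor n^{1/3}\rfloor$.
3. On the examples set aside, fit Fisher's plug-in rule (C) or least squares (R) with features $K^\top x$.

**Theorem 1.** *In tasks (C) and (R), as $n\to\infty$, uniformly over all $p$ and $\theta$ satisfying (2),*
$$R_n^*(\theta)=\mathcal R(\Theta_n(\theta))+o(1)\qquad\text{and}\qquad R_n(\mathcal A_{\rm K},\theta)=\mathcal R(\Theta_n(\theta))+o(1).$$

No regularity of the spectrum is assumed. Spikes, gaps, $p=n$ and $p>n$ are all allowed. By uniformity, the minimax risk over any rotation-invariant family $\mathcal Q$ of such instances is $\sup_{\theta\in\mathcal Q}\mathcal R(\Theta_n(\theta))+o(1)$. The learner $\mathcal A_{\rm K}$ attains it without knowing $\mathcal Q$.

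In regression the formula reduces to a harmonic mean.

**Corollary 2.** *Let $x\sim N(0,\Gamma)$ and $y=\beta^\top x+N(0,s^2)$. Suppose $|\beta|\le C$, and that $s$, $p/n$ and the eigenvalues of $\Gamma$ lie in $[C^{-1},C]$. Compute $\underline m$ and $\underline F$ from $p/n$ and the spectrum of $\Gamma$. Put $D(0)=s^2$ and*
$$D(\lambda)=s^2+\big|\Gamma^{1/2}(I+\underline m(\lambda)\Gamma)^{-1}\beta\big|^2,\qquad\lambda\in B.$$
*Then, uniformly, the minimax prediction risk over rotations of $(\beta,\Gamma)$ and the risk of $\mathcal A_{\rm K}$ both equal*
$$\Big(\int\frac{d\underline F(\lambda)}{D(\lambda)}\Big)^{-1}+o(1).$$

For the next statement, let $dF=d\underline F/\gamma$ on $B$. Let
$$\chi(\lambda)=\frac1{\lambda|\underline m(\lambda)|^2},\qquad \psi(\lambda)=\frac{\gamma-1-2\lambda\operatorname{Re}\underline m(\lambda)}{\lambda}$$
be the Ledoit–Péché shrinkers for covariance and precision [16].

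**Corollary 3 (the model of [1, 2]).** *Let $y=\pm1$ be equiprobable and $x\mid y\sim N(y\delta,\Sigma)$, with $\Sigma$ as in (2), $p/n\to\gamma$ and $H_n\to H$. Let $\sqrt p\,\delta$ have i.i.d. centered coordinates with variance $\alpha^2>0$ and bounded fourth moment. The least limiting error of any equivariant classifier is $\Phi(-\sqrt\Theta)$, where*
$$\Theta=\alpha^4\int_B\frac{\lambda\,\psi(\lambda)^2}{\alpha^2+\gamma\chi(\lambda)}\,dF(\lambda)\ \le\ \alpha^4\int\frac{dH(\sigma)}{\sigma(\alpha^2+\gamma\sigma)}.$$
*The inequality is strict unless $H$ is a point mass.*

When $\Sigma$ is known, the direction $\Omega(\alpha^2+\gamma\Sigma)^{-1}V$ attains the right-hand side. So in this model an unknown covariance with nondegenerate spectrum has an unavoidable cost.

Proposition 10 gives the optimal filters. In the setting of Corollary 3, the optimal shrinker is
$$h(x)=\int\frac{xq(x)-tq(t)}{x-t}\,d\underline F(t),\qquad q=\frac{\alpha^2\psi}{\alpha^2+\gamma\chi},$$
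whenever $q$ extends from $B$ to a $C^1$ function. Otherwise one approximates $q$ by polynomials.

**Plan of the proof.** Sections 3 and 4 realize the large-$n$ limit on a Hilbert space and identify $\Theta$ as the information in the Krylov space. Section 5 shows that no learner can notice if the mean of the test point is replaced by the least favourable vector with the same projection on that space. After this replacement, even a learner who is told all parameters has information at most $\Theta$. Section 6 proves the upper bound.

The Hilbert space is a version of Voiculescu's Fock model [17]. Least favourable directions go back to Stein [18]. The theorem is a rotation-group analogue of the fact that permutation-invariant rules do not asymptotically beat separable ones [19].

## 3. An operator model

Lemma 7 below shows that $\Theta(\gamma,H,G)$ is continuous. By compactness, it therefore suffices to consider a sequence with $(p/n,H_n,G_n)\to(\gamma,H,G)$ weakly, and to prove
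$$\liminf R_n^*\ \ge\ \mathcal R(\Theta)\ \ge\ \limsup R_n(\mathcal A_{\rm K}),\qquad \Theta=\Theta(\gamma,H,G). \tag{6}$$

Take the training labels from one i.i.d. sequence and condition on it. Almost surely $Y^\top Y/n\to I_k$. There are independent standard Gaussian matrices $U$ ($p\times k$) and $Z$ ($p\times(n-k)$) such that
$$V=M+\Sigma^{1/2}U(Y^\top Y)^{-1/2},\qquad S=\Sigma^{1/2}W\Sigma^{1/2},\qquad W=ZZ^\top/n.$$
Let $\delta_a,v_a,u_a$ be the columns of $M$, $V$ and $U/\sqrt p$. Then $v_a=\delta_a+\sqrt\gamma\,\Sigma^{1/2}u_a+o_P(1)$.

Limit objects are written in bold. Define the complex Hilbert spaces
$$\mathcal H_0=L^2(G)\oplus L^2(H)^{\oplus k},\qquad \mathcal H_j=L^2(H)^{\otimes j}\otimes\mathcal H_0,\qquad\mathcal H=\bigoplus_{j\ge0}\mathcal H_j.$$
Here $L^2(G)$ consists of $\mathbb C^k$-valued functions with squared norm $\int f^*dG\,f$. We call $\mathcal H_0$ the *root*.

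Let $\boldsymbol\Sigma$ be multiplication by $\sigma$ in the leftmost tensor factor, and let $\ell w=1\otimes w$. Then
$$\ell^*f(\boldsymbol\Sigma)\ell=\int f\,dH,\qquad \ell^*\mathcal H_0=0.$$
Put $\boldsymbol\Omega=\boldsymbol\Sigma^{-1}$ and
$$\mathbf W=(1+\sqrt\gamma\ell)(1+\sqrt\gamma\ell^*),\qquad\mathbf X=\boldsymbol\Sigma^{1/2}(1+\sqrt\gamma\ell),\qquad \mathbf S=\mathbf X\mathbf X^*.$$
Let $\boldsymbol\delta_a$ be the constant function $e_a$ in $L^2(G)$. Let $\mathbf u_a$ be the constant $1$ in the $a$-th copy of $L^2(H)$, and put $\mathbf v_a=\boldsymbol\delta_a+\sqrt\gamma\,\boldsymbol\Sigma^{1/2}\mathbf u_a$. Write $\mathbf My=\sum_a y_a\boldsymbol\delta_a$.

We also use $\mathcal F=\bigoplus_{j\ge1}L^2(H)^{\otimes j}$. This is the same construction with root $L^2(H)$, and we write $\mathbf u$ for the constant $1$ in that root. For $j\ge1$,
$$\bigoplus_{i\ge j}\mathcal H_i=\mathcal F\otimes\mathcal H_{j-1}.$$

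Call $h$ *admissible* if it is continuous, or is the indicator of an interval whose endpoints are not eigenvalues of $\mathbf S$. There are only countably many such eigenvalues. A *word vector* is obtained from one of $\delta_a,u_a,v_a$ by applying a fixed finite product of matrices $f(\Sigma)$ and $h(S)$, with $f$ continuous and $h$ admissible.

**Lemma 4.** *The inner product of two word vectors converges in probability to the inner product of their bold counterparts.*

*Proof.* Let $b,b'$ be of the form $f(\Sigma)\delta_a$ or $f(\Sigma)u_a$. Let $\Psi$ be a product of matrices $f(\Sigma)$ and $W$. The variables $b'^\top\Psi b$ and $p^{-1}\operatorname{tr}\Psi$ have bounded moments, and variance $O(1/p)$ by the Gaussian Poincaré inequality. So it suffices to identify their limiting means. Note that $\mathbb E\,p^{-1}\operatorname{tr}\Psi=\mathbb E\,u_1^\top\Psi u_1$.

Gaussian integration by parts in the factor $Z$ of the last $W=ZZ^\top/n$ gives
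$$\mathbb E\,b'^\top\Psi Wb=\frac{n-k}n\,\mathbb E\,b'^\top\Psi b+\sum_{\Psi=\Psi_1W\Psi_2}\mathbb E\Big[\frac{\operatorname{tr}\Psi_2}n\,b'^\top\Psi_1Wb+\frac1n\,b'^\top\Psi_1\Psi_2^\top Wb\Big].$$
The terms carrying the explicit final factor $1/n$ vanish in the limit.

In the model, for $\mathbf b\in\mathcal H_0$ and $w\in\mathcal F$,
$$\mathbf W\mathbf b=\mathbf b+\sqrt\gamma\,\mathbf u\otimes\mathbf b,\qquad \mathbf W(w\otimes\mathbf b)=(\mathbf Ww)\otimes\mathbf b+\sqrt\gamma\,\langle\mathbf u,w\rangle\,\mathbf W\mathbf b.$$
Therefore
$$\langle\mathbf b',\boldsymbol\Psi\mathbf W\mathbf b\rangle=\langle\mathbf b',\boldsymbol\Psi\mathbf b\rangle+\gamma\sum_{\Psi=\Psi_1W\Psi_2}\langle\mathbf u,\boldsymbol\Psi_2\mathbf u\rangle\,\langle\mathbf b',\boldsymbol\Psi_1\mathbf W\mathbf b\rangle.$$
The two recursions agree in the limit. Words without $W$ converge by assumption. Induction on the number of factors $W$ proves the lemma when every $h$ is a polynomial.

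For the general case, note that $\|S\|$ is bounded by a constant with probability tending to one. If $w$ is a polynomial word vector, the spectral measure of $S$ at $w$ converges weakly in probability to that of $\mathbf S$ at $\mathbf w$. Thus, for admissible $h$ and polynomial $q$,
$$|(h-q)(S)w|\to|(h-q)(\mathbf S)\mathbf w|.$$
The limit can be made arbitrarily small by the choice of $q$. Replace the factors $h(S)$ by polynomials one at a time, from right to left. ∎

## 4. Spectral analysis of the model

Put $d\rho=\gamma\sigma^2dH$ and $c=\sqrt\gamma\,\boldsymbol\Sigma\ell$, so that $c^*f(\boldsymbol\Sigma)c=\int f\,d\rho$. Define
$$\mathbf T=\mathbf X^*\mathbf X=\boldsymbol\Sigma+c+c^*+\gamma\textstyle\int\sigma\,dH.$$
For $z\in\mathbb C^+\cup B$ write $\zeta=\zeta(z)$, $r=(\zeta-\boldsymbol\Sigma)^{-1}$ and $\eta=\int(\zeta-\sigma)^{-1}d\rho$. The equation $\Lambda(\zeta)=z$ reads $z=\zeta+\gamma\int\sigma\,dH+\eta$. Hence
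$$z-\mathbf T=(\zeta-\boldsymbol\Sigma)+\eta-c-c^*,\qquad \int\frac{d\rho}{|\zeta-\sigma|^2}=1-\frac{\operatorname{Im}z}{\operatorname{Im}\zeta}. \tag{7}$$

**Lemma 5.** *For $b,b'\in\mathcal H_0$ and $z\in\mathbb C^+$,*
$$\langle b',(z-\mathbf T)^{-1}b\rangle=\langle b',rb\rangle, \tag{8}$$
$$\boldsymbol\Sigma^{1/2}(z-\mathbf S)^{-1}b=\frac\zeta z\,(z-\mathbf T)^{-1}\boldsymbol\Sigma^{1/2}b. \tag{9}$$

*Proof.* By (7), $\|rc\|<1$. Let $w=\sum_{j\ge0}(rc)^jrb$. Then $(\zeta-\boldsymbol\Sigma)w=b+cw$ and $c^*w=\eta w$, so $(z-\mathbf T)w=b$. The root component of $w$ is $rb$, which gives (8).

The same equation gives
$$\boldsymbol\Sigma^{1/2}\mathbf X(z-\mathbf T)^{-1}b=(\boldsymbol\Sigma+c)w=\zeta(z-\mathbf T)^{-1}b-b.$$
Apply this to the root vector $\mathbf X^*b=\boldsymbol\Sigma^{1/2}b$, and use $z(z-\mathbf S)^{-1}=1+\mathbf X(z-\mathbf T)^{-1}\mathbf X^*$. This gives (9). ∎

Let $\mathcal K$ be the closed span of the vectors $\mathbf S^j\mathbf v_a$. Let $\mathcal C$ be the closed span of the vectors $\mathbf T^j\boldsymbol\Sigma^{1/2}\mathbf v_a$, and let $\Pi$ be the orthogonal projection onto $\mathcal C$. By (9),
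$$\mathcal C=\boldsymbol\Sigma^{1/2}\mathcal K.$$

Let $\kappa(\sigma,\cdot)$ be the probability measure with Cauchy transform $1/(\zeta(z)-\sigma)$, and let $N=\mathbb R\setminus B$. Stieltjes inversion gives two facts:

- On $B$, the measure $\kappa(\sigma,\cdot)$ has density $\operatorname{Im}\zeta/(\pi|\zeta-\sigma|^2)$.
- On $N$, it is carried by the point $\lambda$ with $\zeta(\lambda)=\sigma$, if there is one, and otherwise vanishes.

By (8), for root vectors $b,b'$ and bounded Borel $h$,
$$\langle b',h(\mathbf T)b\rangle=\iint h(\lambda)\,\kappa(\sigma,d\lambda)\,\langle b',1_{d\sigma}(\boldsymbol\Sigma)b\rangle. \tag{10}$$

The measure $\int\kappa(\sigma,\cdot)\,d\rho(\sigma)$ has Cauchy transform $z-\zeta(z)-\gamma\int\sigma\,dH$. This function is continuous up to $\mathbb R$ and real on $N$. Therefore
$$\kappa(\sigma,N)=0\quad\text{for $H$-almost every }\sigma. \tag{11}$$

The next lemma shows that the Krylov space contains all nonzero spectrum outside the bulk, including outliers.

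**Lemma 6.** *We have $\operatorname{Ran}1_N(\mathbf T)\subset\mathcal C$ and $\operatorname{Ran}1_{N\setminus\{0\}}(\mathbf S)\subset\mathcal K$. If $\gamma\le1$, then $\ker\mathbf S=0$. If $\gamma>1$, the nonzero spectrum of $\mathbf S$ is bounded away from $0$.*

*Proof.* By (10) and (11), $1_N(\mathbf T)$ annihilates the $L^2(H)$ summands of the root. For $b\in\mathcal H_0$ and bounded continuous $f$ on $\mathbb R$, expanding the square with (10) gives
$$\big|1_N(\mathbf T)f(\boldsymbol\Sigma)b-(1_N\,f\circ\zeta)(\mathbf T)b\big|^2=\iint_N|f(\sigma)-f(\zeta(\lambda))|^2\,\kappa(\sigma,d\lambda)\,\langle b,1_{d\sigma}(\boldsymbol\Sigma)b\rangle=0.$$
Consequently
$$1_N(\mathbf T)f(\boldsymbol\Sigma)\boldsymbol\Sigma^{1/2}\boldsymbol\delta_a=(1_N\,f\circ\zeta)(\mathbf T)\,\boldsymbol\Sigma^{1/2}\mathbf v_a\in\mathcal C. \tag{12}$$
Thus $1_N(\mathbf T)\mathcal H_0\subset\mathcal C$.

Let $\mathcal Y=\operatorname{Ran}1_N(\mathbf T)\cap\mathcal C^\perp$. This space is $\mathbf T$-invariant, and it is orthogonal to $\mathcal H_0$ by what we just proved.

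Suppose $\mathcal Y\subset\bigoplus_{i\ge j}\mathcal H_i=\mathcal F\otimes\mathcal H_{j-1}$ for some $j\ge1$. The compression of $\mathbf T$ to this space is $\mathbf T'=\mathbf T_{\mathcal F}\otimes I$, where $\mathbf T_{\mathcal F}$ is the operator $\mathbf T$ of the model $\mathcal F$. Since $\mathbf T'$ agrees with $\mathbf T$ on $\mathcal Y$, we have $\mathcal Y\subset\operatorname{Ran}1_N(\mathbf T')$. By (10) and (11) applied in $\mathcal F$, the projection $1_N(\mathbf T')$ annihilates $\mathcal H_j$. So $\mathcal Y\perp\mathcal H_j$.

By induction $\mathcal Y=0$. Since $\Pi$ commutes with $\mathbf T$, the first inclusion follows.

Next, $\mathbf X\mathbf T^j\boldsymbol\Sigma^{1/2}\mathbf v_a=\mathbf S^{j+1}\mathbf v_a$, so $\mathbf X\mathcal C\subset\mathcal K$. Hence $\mathbf S1_N(\mathbf S)=\mathbf X1_N(\mathbf T)\mathbf X^*$ has range in $\mathcal K$. Taking closures gives the second inclusion.

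If $\gamma\le1$ and $(1+\sqrt\gamma\ell^*)w=0$, then $w=(-\sqrt\gamma\ell^*)^jw\to0$ as $j\to\infty$. So $\ker\mathbf S=0$. If $\gamma>1$, then $\mathbf T\succeq(\sqrt\gamma-1)^2/C$, and $\mathbf S$ and $\mathbf T$ have the same nonzero spectrum. ∎

**Lemma 7.** *For $y\in\mathbb R^k$,*
$$y^\top\Theta y=|\Pi\boldsymbol\Sigma^{-1/2}\mathbf My|^2=\sup_{w\in\mathcal K}\big[2\operatorname{Re}\langle\mathbf My,w\rangle-\langle w,\boldsymbol\Sigma w\rangle\big]. \tag{13}$$
*Moreover, $\Theta(\gamma,H,G)$ is jointly continuous under weak convergence.*

*Proof.* The second equality follows from $\mathcal C=\boldsymbol\Sigma^{1/2}\mathcal K$.

For the first, we compute the squared distance from $\boldsymbol\Sigma^{-1/2}\mathbf My$ to $\mathcal C$. By Lemma 6, the spectral part on $N$ contributes nothing. By (10) and (7), the part on $B$ of the squared distance to $\sum_aq_a(\mathbf T)\boldsymbol\Sigma^{1/2}\mathbf v_a$ is
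$$\frac1\pi\int_B\big[y^\top A_{-1}y-2\operatorname{Re}(q^*A_0y)+q^*(I+A_1)q\big]\operatorname{Im}\zeta\,d\lambda.$$
The pointwise minimizer is $q=(I+A_1)^{-1}A_0y$, and its bounded truncations approach the minimum. Subtracting the minimum from $|\boldsymbol\Sigma^{-1/2}\mathbf My|^2$ gives (4).

The supremum in (13) may be restricted to real linear combinations of the $\mathbf S^j\mathbf v_a$. For fixed coefficients, the bracket is continuous in $(\gamma,H,G)$. So $y^\top\Theta y$ is lower semicontinuous.

Now let $(\gamma_i,H_i,G_i)\to(\gamma,H,G)$. Then $\Lambda_i\to\Lambda$ locally uniformly on $\mathbb C^+$. By Hurwitz's theorem, every $\lambda\in B$ eventually lies in $B_i$, and $\zeta_i(\lambda)\to\zeta(\lambda)$. The integrand in (4) thus converges pointwise on $B$. It is positive semidefinite, being a Schur complement of a positive semidefinite matrix. Fatou's lemma gives upper semicontinuity of $y^\top\Theta y$. ∎

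The last ingredient is that $\boldsymbol\Omega$, compressed to a short spectral window of $\mathbf S$ in the bulk, is nearly scalar *in operator norm*. This is similar in spirit to eigenstate thermalization [20], but it needs no local law.

**Lemma 8.** *Let $B_0\subset B$ be compact and write $\mathbf P_I=1_I(\mathbf S)$. Uniformly over intervals $I\subset B_0$,*
$$\|\mathbf P_I[\boldsymbol\Omega,\mathbf S]\mathbf P_I\|=o(|I|)\qquad\text{as }|I|\to0.$$

*Proof.* Fix $\lambda\in B$, and consider any sequence of unit vectors $a$ with $(\mathbf S-\lambda)a\to0$. We claim that $\langle a,\boldsymbol\Omega a\rangle$ tends to a number $\psi_\lambda$ depending only on $\lambda$. Write $\approx$ for equality up to a term tending to zero.

Put $w=\mathbf X^*a/\lambda$. Then $a\approx\mathbf Xw$ and $(\mathbf T-\lambda)w\approx0$. By (7), the operators $J_+=rc$ and $J_-=r^*c$ are isometries.

Let $w'=(c^*-\eta)w$. By (7), $w\approx rcw+rw'$. Applying $c^*$ and using $c^*rc=\eta$ gives
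$$w'\approx c^*rw'=J_-^*w'.$$
Since $J_-$ is an isometry,
$$|w'-J_-w'|^2=2|w'|^2-2\operatorname{Re}\langle J_-^*w',w'\rangle\to0.$$
The same argument with $\bar\zeta$ shows that $w''=(c^*-\bar\eta)w$ satisfies $w''\approx J_+w''$.

Now $w''-w'=(\eta-\bar\eta)w$, and $\operatorname{Im}\eta=-\operatorname{Im}\zeta\ne0$. So there are bounded sequences $w_\pm$ with
$$w=w_++w_-,\qquad w_\pm\approx J_\pm w_\pm.$$
The operator $J_+^*J_-$ is the scalar $\int(\bar\zeta-\sigma)^{-2}d\rho$. Its real part is strictly less than $\int|\zeta-\sigma|^{-2}d\rho=1$. Since $\langle w_+,w_-\rangle\approx\langle J_+w_+,J_-w_-\rangle$, it follows that $\langle w_+,w_-\rangle\to0$.

With $\varphi(\sigma)=\sqrt{\gamma\sigma}\,\zeta/(\zeta-\sigma)$, we obtain
$$a\approx\sum_\pm\boldsymbol\Sigma^{1/2}(J_\pm+\sqrt\gamma\ell)w_\pm=\varphi(\boldsymbol\Sigma)\ell w_++\bar\varphi(\boldsymbol\Sigma)\ell w_-.$$
Hence
$$\langle a,f(\boldsymbol\Sigma)a\rangle\approx(|w_+|^2+|w_-|^2)\int f|\varphi|^2dH.$$
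Taking $f=1$ and $f=1/\sigma$ proves the claim.

If the lemma failed, it would fail along intervals $I$ shrinking to some $\lambda\in B_0$. By the claim and self-adjointness, $\|\mathbf P_I(\boldsymbol\Omega-\psi_\lambda)\mathbf P_I\|\to0$. But for any $\lambda_I\in I$,
$$\mathbf P_I[\boldsymbol\Omega,\mathbf S]\mathbf P_I=\big[\mathbf P_I(\boldsymbol\Omega-\psi_\lambda)\mathbf P_I,\ \mathbf P_I(\mathbf S-\lambda_I)\big].$$
The right side has norm $o(|I|)$, a contradiction. ∎

## 5. The lower bound

In view of (3), let $g$ be Haar distributed. In this section $(M,\Sigma)$ denotes the rotated parameter $g\theta$. Lemma 4 still applies, because the law of inner products of word vectors does not depend on $g$. We continue to condition on the training labels. Let $z_0\sim N(0,I_p)$ be independent of everything else.

**Proposition 9 (invisibility).** *For every $\varepsilon>0$ there are $p\times k$ matrices $M'=M'(g,X,Y)$ with the following properties.*

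1. *$M'^\top\Omega M'$ converges in probability to a deterministic $\Theta'\preceq\Theta$.*
2. *For each $y\in\mathbb R^k$, with $C'$ depending only on $C$,*
$$\limsup_n\ \sup_{|\phi|\le1}\big|\mathbb E\,\phi(X,My+\Sigma^{1/2}z_0)-\mathbb E\,\phi(X,M'y+\Sigma^{1/2}z_0)\big|\le C'\varepsilon(1+|y|^2).$$

*Proof.* **Step 1: a partition of the spectrum.** Put
$$\boldsymbol\Xi=\boldsymbol\Sigma^{1/2}(1-\Pi)\boldsymbol\Sigma^{-1/2}\mathbf M.$$
Its columns are orthogonal to $\mathcal K$. By Lemma 6, their spectral measures under $\mathbf S$ are carried by $B$, together with $\{0\}$ if $\gamma>1$. Choose a finite union $B_0\subset B$ of compact intervals with $\|1_{B\setminus B_0}(\mathbf S)\boldsymbol\Xi\|\le\varepsilon$. Here and below, all endpoints avoid the eigenvalues of $\mathbf S$.

Partition $\mathbb R$ into finitely many nondegenerate intervals, called cells, so that $B_0$ is a union of cells $I_1,\dots,I_J$. If $\gamma>1$, include a bounded cell $I_0$ around $0$ that contains no nonzero spectrum of $\mathbf S$. Call $I_1,\dots,I_J$, and $I_0$ when present, the *good* cells. Write $\mathbf P_j=\mathbf P_{I_j}$ and $\mathbf P_{\rm bad}=1-\sum_j\mathbf P_j$, with the same notation in finite dimension.

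For each good cell put
$$a_j=\gamma\,|\mathbf P_j\boldsymbol\Sigma^{1/2}\mathbf u_1|^2.$$
Since $u_1$ is independent of $S$, Lemma 4 gives $\operatorname{tr}(P_j\Sigma)/n\to a_j$ in probability. In particular, $a_0\ge(\gamma-1)/C>0$ when $\gamma>1$.

By (8) and (9), the spectral measure of $\mathbf S$ at $\sqrt\gamma\,\boldsymbol\Sigma^{1/2}\mathbf u_1$ has Cauchy transform $1-\zeta/z$. So for $j\ge1$,
$$a_j=\int_{I_j}\frac{\operatorname{Im}\zeta}{\pi\lambda}\,d\lambda\ \ge\ c_0|I_j|,$$
where $c_0>0$ depends on $B_0$ but not on the partition.

Let $\mathcal K'\subset\mathcal K$ be the span of the vectors $\mathbf P_I\mathbf v_a$ over all cells $I$. Define $\Pi'$ and $\boldsymbol\Xi'$ from $\mathcal K'$ as $\Pi$ and $\boldsymbol\Xi$ were defined from $\mathcal K$.

Let the lengths of the cells that meet the spectrum, other than $I_0$, tend to zero. Then $\mathcal K'$ approximates each $\mathbf S^i\mathbf v_a$, so $\Pi'\to\Pi$ strongly. Using Lemma 8, we can therefore fix a partition such that
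$$\|\mathbf P_{\rm bad}\boldsymbol\Xi'\|\le2\varepsilon,\qquad\|\mathbf P_j[\boldsymbol\Omega,\mathbf S]\mathbf P_j\|\le\varepsilon a_j\quad\text{for every good }j. \tag{14}$$
For $j=0$ the compressed commutator is zero.

**Step 2: definition of $M'$.** For a good cell, the Gram matrix of $(\mathbf P_j\mathbf v_a)_a$ is at least $a_jI_k$. This is because the summands of the root generate mutually orthogonal invariant subspaces. So the vectors $\mathbf P_j\mathbf v_a$ from good cells are linearly independent. Complete them to a basis of $\mathcal K'$ using some of the remaining vectors $\mathbf P_I\mathbf v_a$.

Let $\mathcal K'_n\subset\mathbb R^p$ be the span of the corresponding vectors $P_Iv_a$. This space depends only on the training data. With $K$ a basis matrix of $\mathcal K_n'$, set
$$M'=\Sigma K(K^\top\Sigma K)^{-1}K^\top M,\qquad\xi=(M-M')y.$$
Then $\xi\perp\mathcal K_n'$. Also $\Sigma^{-1/2}M'$ is an orthogonal projection of $\Sigma^{-1/2}M$, so $|\xi|$ and $|M'y|$ are at most $C^2|y|$.

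The limiting Gram matrix of the chosen vectors is invertible. Thus $M'y$ and $\xi$ are linear combinations of word vectors whose coefficients converge in probability. Lemma 4 therefore applies to them, with $\xi$ corresponding to $\boldsymbol\Xi'y$. In particular,
$$y^\top M'^\top\Omega M'y\to|\Pi'\boldsymbol\Sigma^{-1/2}\mathbf My|^2\le y^\top\Theta y.$$
This proves property 1.

**Step 3: interpolation.** For $t\in[0,1]$ let
$$\bar x=M'y+t\xi,\qquad x=\bar x+\Sigma^{1/2}z_0.$$
The endpoints $t=0$ and $t=1$ give the two laws in property 2. Differentiating the Gaussian density of $x$,
$$\frac d{dt}\,\mathbb E\,\phi(X,x)=\mathbb E\big[\phi(X,x)\,\xi^\top\Omega(x-\bar x)\big]. \tag{15}$$
The joint density of $(g,X,x)$, with respect to Haar and Lebesgue measure, is a constant multiple of
$$f_t=\exp\Big\{-\frac n2\operatorname{tr}(\Omega S)-\frac12\operatorname{tr}\big[(V-M)^\top\Omega(V-M)Y^\top Y\big]-\frac12(x-\bar x)^\top\Omega(x-\bar x)\Big\}.$$

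**Step 4: an exact identity.** Fix $(X,x)$ and a good cell $j$. Let $Q_j$ project onto the orthogonal complement of the columns of $P_jV$ inside $\operatorname{Ran}P_j$. Put
$$d_j=\operatorname{rank}Q_j,\qquad x^{(j)}=Q_jx,\qquad \xi_j=Q_j\xi=P_j\xi.$$
The last equality holds because $\xi\perp\mathcal K_n'$.

Let $E=Q_jEQ_j$ be antisymmetric. The rotation $e^{sE}$ fixes $V$ and every vector of $\mathcal K_n'$. Under $g\mapsto e^{sE}g$, the matrices $K^\top M$ and $K^\top\Sigma K$ are therefore unchanged. So $M$, $M'$, $\xi$ and $\bar x$ are all multiplied by $e^{sE}$, while $\Omega$ is conjugated by it. The middle term of $\log f_t$ is unchanged. Writing $\partial_E$ for the derivative at $s=0$, we get
$$\partial_E\xi=E\xi,\qquad\partial_E\log f_t=-\frac n2\operatorname{tr}\big(E[\Omega,S]\big)+(Ex)^\top\Omega(x-\bar x).$$

Let $(e_i)$ be an orthonormal basis of $\operatorname{Ran}Q_j$, and put $E_i=e_ix^{(j)\top}-x^{(j)}e_i^\top$. These matrices do not depend on $g$. By invariance of Haar measure,
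$$\sum_i\int\partial_{E_i}\big((e_i^\top\xi)f_t\big)\,dg=0.$$
We have
$$\sum_ie_i^\top E_i\xi=(d_j-1)\,x^\top\xi_j,\qquad\sum_i(e_i^\top\xi)E_i=\xi_jx^{(j)\top}-x^{(j)}\xi_j^\top.$$
Substituting gives
$$\mathbb E\Big[\,|x^{(j)}|^2\,\xi_j^\top\Omega(x-\bar x)-n\,x^{(j)\top}[\Omega,S]\xi_j-(x^\top\xi_j)\big(x^{(j)\top}\Omega(x-\bar x)-d_j+1\big)\ \Big|\ X,x\Big]=0. \tag{16}$$

**Step 5: estimates.** Given $(g,X)$, the vector $x$ is Gaussian with bounded mean and covariance $\Sigma$. Hence, in $L^2$ and uniformly in $t$,
$$|x^{(j)}|^2=\operatorname{tr}(Q_j\Sigma)+O(\sqrt p),\qquad x^{(j)\top}\Omega(x-\bar x)=d_j+O(\sqrt p).$$
Both $x^\top\xi_j$ and $\xi_j^\top\Omega(x-\bar x)$ are $O(1)$ in $L^2$. Since $P_j-Q_j$ has rank at most $k$, we also have $\operatorname{tr}(Q_j\Sigma)/n\to a_j$ in $L^2$.

Multiply (16) by $\phi(X,x)/(na_j)$, take expectations, and sum over the finitely many good cells. Together with (15), this gives
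$$\frac d{dt}\mathbb E\,\phi=\mathbb E\big[\phi\,x^\top\omega\big]+\mathbb E\big[\phi\,(P_{\rm bad}\xi)^\top\Omega(x-\bar x)\big]+o(1),\qquad\omega=\sum_j\frac{Q_j[\Omega,S]\xi_j}{a_j}.$$
The error is uniform in $t$ and in $|\phi|\le1$.

The vectors $\omega$ and $P_{\rm bad}\xi$ are functions of $(g,X)$, and they are bounded uniformly in $n$. The summands of $\omega$ are orthogonal. By Lemma 4 and (14), in probability,
$$|\omega|^2\le\sum_j\frac{|P_j[\Omega,S]P_j\xi|^2}{a_j^2}\ \longrightarrow\ \sum_j\frac{|\mathbf P_j[\boldsymbol\Omega,\mathbf S]\mathbf P_j\boldsymbol\Xi'y|^2}{a_j^2}\le\varepsilon^2|\boldsymbol\Xi'y|^2\le\varepsilon^2C^4|y|^2.$$
Likewise $|P_{\rm bad}\xi|\le2\varepsilon|y|+o_P(1)$. Therefore
$$\Big|\frac d{dt}\mathbb E\,\phi\Big|\le\mathbb E\big[(|\bar x|+\sqrt C)\,|\omega|\big]+\sqrt C\,\mathbb E|P_{\rm bad}\xi|+o(1)\le C'\varepsilon(1+|y|^2)+o(1).$$
Integrating over $t\in[0,1]$ proves property 2. ∎

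**Proof of the first inequality in (6).** Truncate the loss at a level $b\ge1$. Let $\mathcal R_b(\Theta)$ be the corresponding Bayes risk; it is also continuous and nonincreasing.

Take any sequence of learners, and replace the test point by $M'y_0+\Sigma^{1/2}z_0$. Apply property 2 with $\phi$ equal to the learner's expected truncated loss divided by $b$. Then integrate over $y_0$ and the training labels, using the reverse Fatou lemma. The Haar-averaged truncated risk changes by at most $bC'\varepsilon(1+k)+o(1)$.

In the modified problem, reveal $g$ to the learner. The label $y_0$ is independent of $(g,X,Y)$, and given these and $y_0$ the test point has law $N(M'y_0,\Sigma)$. So the truncated risk is at least
$$\mathbb E\,\mathcal R_b(M'^\top\Omega M')\to\mathcal R_b(\Theta')\ge\mathcal R_b(\Theta).$$
Letting $\varepsilon\to0$ gives $\liminf R_n^*\ge\mathcal R_b(\Theta)$.

In task (C), $\mathcal R_b=\mathcal R$. In task (R), the posterior is Gaussian, so by symmetry and unimodality its mean is optimal for the truncated loss as well. Hence $\mathcal R_b(\Theta)\uparrow1/(1+\Theta)$ as $b\to\infty$. ∎

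## 6. The upper bound

Condition on the examples that $\mathcal A_{\rm K}$ uses to build $K$. The remaining pairs $(K^\top x_i,y_i)$, including the test pair, follow model (1) in dimension $p_0\le kd=o(n_0)$. Their Mahalanobis matrix is
$$\Theta_K=M^\top K(K^\top\Sigma K)^{-1}K^\top M\preceq M^\top\Omega M.$$
It satisfies
$$y^\top\Theta_Ky=\max_{w\in\operatorname{Ran}K}\big[2w^\top My-w^\top\Sigma w\big].$$

Since $d\to\infty$, every fixed combination of the vectors $S^jv_a$ eventually lies in $\operatorname{Ran}K$. Lemma 4 applies with $n-n_0\sim n$ samples. By (13) and a finite net of the unit sphere in $\mathbb R^k$, for each $\varepsilon>0$ we have $\Theta_K+\varepsilon I\succeq\Theta$ with probability tending to one. Hence
$$\limsup\mathbb E\,\mathcal R(\Theta_K)\le\mathcal R(\Theta).$$
It remains to show that the classical procedures attain $\mathcal R(\Theta_K)$.

In task (R), least squares with $p_0$ Gaussian features and $n_0$ examples has risk exactly
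$$\mathcal R(\Theta_K)\Big(1+\frac{p_0}{n_0-p_0-1}\Big).$$

In task (C), Fisher's rule maximizes
$$\log\mu(\{y\})+y^\top\hat M^\top\hat\Sigma^{-1}K^\top x_0-\tfrac12y^\top\hat M^\top\hat\Sigma^{-1}\hat My,$$
where $\hat M$ and $\hat\Sigma$ are given by (5) for the reduced sample. The rule is invariant under invertible linear maps of the features, so we may assume $K^\top\Sigma K=I$. Then
$$\|\hat M-K^\top M\|+\|\hat\Sigma-I\|=O_P\big(\sqrt{p_0/n_0}\big)=o_P(1).$$
The test features are independent of these estimates. Given the label, they have bounded mean and identity covariance. So the finitely many scores differ from the Bayes scores by $o_P(1)$, and the excess risk tends to zero.

This proves (6), and hence Theorem 1. ∎

## 7. Closed forms

**Proof of Corollary 2.** Put
$$\tau^2=s^2+\beta^\top\Gamma\beta,\qquad\delta=\Gamma\beta/\tau,\qquad\Sigma=\Gamma-\delta\delta^\top.$$
Then $(x,y/\tau)$ follows model (1) with $M=\delta$. Since $(s^2/\tau^2)\Gamma\preceq\Sigma\preceq\Gamma$, condition (2) holds with a larger constant. The number $\tau$ is constant on the orbit, and $\mathcal A_{\rm K}$ is scale-equivariant in $y$. So both risks equal $\tau^2/(1+\Theta_n)+o(1)$.

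By eigenvalue interlacing and uniform continuity of $\Theta$, we may take $H$ to be the spectral distribution of $\Gamma$ while keeping $G=G_n$.

Let $e=1-\delta^\top(\zeta-\Sigma)^{-1}\delta$. The Sherman–Morrison formula gives
$$1+\delta^\top\Omega\delta=\frac{\tau^2}{s^2},\qquad\frac{\tau^2}e=s^2+\zeta\,\beta^\top\Gamma(\zeta-\Gamma)^{-1}\beta. \tag{17}$$
On $B$, partial fractions give
$$A_0\operatorname{Im}\zeta=\operatorname{Im}e,\qquad(1+A_1)\operatorname{Im}\zeta=\operatorname{Im}(\zeta e),\qquad A_{-1}\operatorname{Im}\zeta=\operatorname{Im}\frac e\zeta+\frac{\tau^2}{s^2}\frac{\operatorname{Im}\zeta}{|\zeta|^2}.$$
We also use the elementary identity
$$\operatorname{Im}(e/\zeta)\operatorname{Im}(\zeta e)=(\operatorname{Im}e)^2-|e|^2(\operatorname{Im}\zeta)^2/|\zeta|^2,$$
and the consequence $|e|^2\operatorname{Im}\zeta/\operatorname{Im}(\zeta e)=\tau^2/D$ of (17). Together these show that the integrand of (4) equals
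$$\frac{\operatorname{Im}\zeta}{|\zeta|^2}\Big(\frac{\tau^2}{s^2}-\frac{\tau^2}D\Big).$$
Therefore
$$1+\Theta=\frac{\tau^2}{s^2}-\int_B\Big(\frac{\tau^2}{s^2}-\frac{\tau^2}D\Big)d\underline F=\tau^2\int\frac{d\underline F}D.\qquad∎$$

**Proof of Corollary 3.** By the fourth moment bound, $G_n\to\alpha^2H$ in probability. Apply Theorem 1 conditionally on $\delta$. By (11), the first term of (4) cancels the $A_{-1}$ term, so
$$\Theta=\frac1\pi\int_B\frac{A_0^2}{1+A_1}\operatorname{Im}\zeta\,d\lambda.$$

Write $b_j=\gamma\int\sigma^j|\zeta-\sigma|^{-2}dH$, so that $A_j=\alpha^2b_j/\gamma$. These three numbers are determined as follows.

- By (7), $b_2=1$.
- The equation $\Lambda(\zeta)=\lambda$ gives $\lambda/\zeta=1+b_1\bar\zeta-b_2$, so $b_1=1/\chi$.
- The identity $|\zeta|^2b_0-2b_1\operatorname{Re}\zeta+b_2=\gamma$ gives $b_0=\psi/\chi$.

Since $\pi^{-1}\operatorname{Im}\zeta\,d\lambda=\gamma\lambda\chi\,dF$, the stated formula follows.

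Finally, $1+A_1=\int(\alpha^2\sigma+\gamma\sigma^2)|\zeta-\sigma|^{-2}dH$. By Cauchy–Schwarz,
$$\frac{A_0^2}{1+A_1}\le\int\frac{\alpha^4\,dH(\sigma)}{(\alpha^2\sigma+\gamma\sigma^2)\,|\zeta-\sigma|^2},$$
with strict inequality unless $H$ is a point mass. Multiply by $\operatorname{Im}\zeta/\pi$, integrate over $B$, and use (11). ∎

We finish with the optimal filters. Let $k=1$ and work along a convergent sequence with $G\ne0$. In regression, assume also that $s$ and the spectral measure of $\Gamma$ at $\beta$ converge. For real $q\in C^1(\mathbb R)$ define
$$h_q^{\rm C}(x)=\int\frac{xq(x)-tq(t)}{x-t}\,d\underline F(t),\qquad h_q^{\rm R}(x)=\int\frac{q(t)-q(x)}{x-t}\,d\underline F(t).$$

**Proposition 10.** *In each case below, the limiting risk of the rule tends to the optimal risk as $q\to q^*$ in $L^2(\nu)$. It equals the optimal risk if $q=q^*$ holds $\nu$-almost everywhere.*

*(a) Two symmetric classes, with the rule $\operatorname{sign}(x_0^\top h_q^{\rm C}(S)V)$. Here $\nu=\int\kappa(\sigma,\cdot)(\sigma\,dG+d\rho)$, and*
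$$q^*=\frac{A_0}{1+A_1}\ \text{ on }B,\qquad q^*=\frac1\zeta\ \text{ on }N.$$

*(b) Regression, with $\hat\beta=h_q^{\rm R}(XX^\top/n)\,XY/n$. Here $\nu$ has Cauchy transform $\tau^2/(\zeta e)$, with $e$ the limit of the function in (17), and*
$$q^*=\frac{1/D}{\int d\underline F/D}\ \text{ on }B\cup\{0\},\qquad q^*=0\ \text{ elsewhere}.$$

*Proof.* (a) For $q=(z-\cdot)^{-1}$ we have $h_q^{\rm C}=(z/\zeta)q$. So (9) reads
$$\boldsymbol\Sigma^{1/2}h_q^{\rm C}(\mathbf S)\mathbf v=q(\mathbf T)\boldsymbol\Sigma^{1/2}\mathbf v.$$
Expansion at $z=\infty$ extends this to polynomials, and approximation extends it to $C^1$ functions.

The measure $\nu$ is the spectral measure of $\mathbf T$ at $\boldsymbol\Sigma^{1/2}\mathbf v$. By (12) and the proof of Lemma 7,
$$q^*(\mathbf T)\boldsymbol\Sigma^{1/2}\mathbf v=\Pi\boldsymbol\Sigma^{-1/2}\boldsymbol\delta.$$
The error of a direction $w$ is $\Phi(-w^\top\delta/|\Sigma^{1/2}w|)$. The claim follows from Lemma 4 and (13).

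(b) Rescale so that $\tau=1$. Then $XX^\top/n=S+VV^\top+o_P(1)$ and $XY/n=V+o_P(1)$. The risk of a coefficient vector $w$ is $(1-w^\top\delta)^2+|\Sigma^{1/2}w|^2$.

Put $\hat{\mathbf S}=\mathbf S+\mathbf v\mathbf v^*$ and $\mathbf b=\boldsymbol\Sigma^{1/2}\mathbf v$. On $\mathbb C\oplus\mathcal H$ define
$$\mathbf T^+=\begin{pmatrix}|\mathbf v|^2&\mathbf b^*\\ \mathbf b&\mathbf T\end{pmatrix}.$$
Lemma 5 gives
$$z-|\mathbf v|^2-\langle\mathbf b,(z-\mathbf T)^{-1}\mathbf b\rangle=\zeta e,\qquad 1-\langle\mathbf v,(z-\mathbf S)^{-1}\mathbf v\rangle=\zeta e/z.$$
By the Schur complement and Sherman–Morrison formulas,
$$(z-\mathbf T^+)^{-1}(1\oplus0)=\frac{1\oplus(z-\mathbf T)^{-1}\mathbf b}{\zeta e},\qquad\boldsymbol\Sigma^{1/2}(z-\hat{\mathbf S})^{-1}\mathbf v=\frac{(z-\mathbf T)^{-1}\mathbf b}e.$$
So for resolvents $q$, and then for all $q\in C^1$, the vector $w=h_q^{\rm R}(\hat{\mathbf S})\mathbf v$ satisfies
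$$q(\mathbf T^+)(1\oplus0)=\Big(\int q\,d\underline F-\langle\boldsymbol\delta,w\rangle\Big)\oplus\big(-\boldsymbol\Sigma^{1/2}w\big).$$
The left side has squared norm $\int q^2d\nu$. Thus the square root of the limiting risk differs from $(\int q^2d\nu)^{1/2}$ by at most $|\int q\,d\underline F-1|$.

By (17), the description of $\kappa$, and the fact that $\zeta(0)\le0$, the measure $\nu$ is $D\,d\underline F$ plus a measure on $N\setminus\{0\}$. Hence, as $q\to q^*$ in $L^2(\nu)$,
$$\int q\,d\underline F\to1,\qquad\int q^2d\nu\to\Big(\int\frac{d\underline F}D\Big)^{-1}.\qquad∎$$

## 8. Scope

The theorem assumes Gaussian data, a common covariance across classes, and a bounded condition number. It gives no rate of convergence.

A method that exploits a preferred basis, such as the lasso, can beat $\mathcal R(\Theta_n)$ at particular instances. Theorem 1 shows that such knowledge of the orientation is necessary for any asymptotic improvement on spectral shrinkage.
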